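\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbf E}
\newcommand{\Prob}{\mathbf P}
\newcommand{\acal}{\mathcal A}
\newcommand{\bcal}{\mathcal B}
\newcommand{\gcal}{\mathcal G}
\newcommand{\kcal}{\mathcal K}
\newcommand{\wcal}{\mathcal W}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\om}{\omega}
\newcommand{\ga}{\gamma}
\newcommand{\ep}{\varepsilon}

\newtheorem{theo}{{\sc Theorem}}[section]
\newtheorem{cor}[theo]{{\sc Corollary}}
\newtheorem{lem}[theo]{{\sc Lemma}}
\newtheorem{prop}[theo]{{\sc Proposition}}
\newtheorem{defin}[theo]{{\sc Definition}}

\title{A finitary Poisson coding of random complex zeros}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The zeros of the Gaussian entire function form a rigid point process whose
law is invariant under the isometries of the plane. We prove that this
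process is an isometry-equivariant finitary factor of the Poisson process:
the zeros in a bounded set can be read off exactly from the Poisson points
in a random bounded window. Hence the zero process is an increasing union
of finitely dependent point processes. No such coding exists for the
modulus of the function, or for zero hypersurfaces in higher dimensions.
\end{abstract}

\maketitle

\section{Introduction}

Zeros of Gaussian analytic functions were studied as models of quantum
chaos and of charged particle systems by Bogomolny--Bohigas--Leboeuf
\cite{BBL}, Hannay \cite{Han} and Forrester--Honner \cite{FH}, and then by
Sodin--Tsirelson \cite{ST} and many others; see \cite{HKPV}. In the planar
model, distant zeros are almost independent, in senses made precise by
Nazarov--Sodin--Volberg \cite{NSV} and Nazarov--Sodin \cite{NS1,NS2}.
Nevertheless the process is rigid. Ghosh and Peres \cite{GP} proved that
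the zeros outside a disk determine the number and the sum of the zeros
inside it.

Ergodic theory measures the distance of a process from independence by
asking how it can be built from independent randomness. The general theory
of factors and isomorphisms for amenable groups is due to Ornstein--Weiss
\cite{OW}. It was applied to determinantal processes by Lyons--Steif
\cite{LS} and Osada \cite{Os}. A general factor map may have to read all of
its input to produce any part of its output, whereas a \emph{finitary} map
reads only a random bounded part. Finitary codings were constructed for
Bernoulli shifts by Keane--Smorodinsky \cite{KS}, for lattice spin systems
in \cite{BS,GGL,Fa}, for finitely dependent and Poisson representable
fields by Spinka \cite{Sp1,Sp2}, and for certain Markov flows by Soo
\cite{Soo}. For point processes, Holroyd--Lyons--Soo \cite{HLS} and
Soo--Wilkens \cite{SW} constructed finitary factors and isomorphisms
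between Poisson processes. This article settles the existence of a
finitary coding for random complex zeros, which to our knowledge was open.

To state the result, let
\begin{equation}\label{GEF}
F(z)=\sum_{k=0}^\infty c_k\frac{z^k}{\sqrt{k!}}
\end{equation}
be the Gaussian entire function, where the $c_k$ are independent standard
complex Gaussian variables. We write $Z_f$ for the zero set of an entire
function $f$. Let $\Pi$ be a Poisson process of intensity $1$ in $\C$. A
measurable map $\Phi$ from point configurations to point configurations is
\emph{equivariant} if, for $\om$ in a set of full Poisson measure,
$\Phi(g\om)=g\Phi(\om)$ for all isometries $g$. It is \emph{finitary} if
there is a set $\Omega_0$ of full measure with the following property: for
each $\om\in\Omega_0$ and each bounded set $B$, there is an $r<\infty$
such that
\begin{equation}\label{finitary}
\om'\in\Omega_0,\quad \om'\cap D(0,r)=\om\cap D(0,r)
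\quad\Longrightarrow\quad \Phi(\om')\cap B=\Phi(\om)\cap B .
\end{equation}
Here $D(x,r)$ is the open disk with center $x$ and radius $r$.

\begin{theo}\label{main}
There is an equivariant finitary map $\Phi$ such that $\Phi(\Pi)$ has the
same law as $Z_F$.
\end{theo}

The almost independence theorems of \cite{NSV,NS1} approximate $F$ on
separated sets by independent functions, with a small error. In
\eqref{finitary} no error in the positions of the zeros is allowed. This
gives an exact form of independence:

\begin{cor}\label{dependent}
On a suitable probability space, $Z_F$ is the union of an increasing,
jointly isometry-invariant sequence of point processes $Z^{(r)}$,
$r=1,2,\dots$, such that the restrictions of $Z^{(r)}$ to any two sets at
distance greater than $2r+2$ are independent.
\end{cor}

In particular, one obtains a finitely dependent process by deleting an
arbitrarily small proportion of the zeros.

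The zeros of $F$ determine $|F|$ almost surely \cite{GP}. However,
Theorem~\ref{main} extends neither to the modulus nor to hypersurfaces:

\begin{prop}\label{negative}
The following are not translation-equivariant finitary factors of a
Poisson process:
\begin{enumerate}
\item[(i)] the stationary field $|F(z)|e^{-|z|^2/2}$ on $\C$;
\item[(ii)] the zero set of the Gaussian entire function on $\C^m$ with
covariance $e^{z\cdot\bar w}$, for $m\ge2$.
\end{enumerate}
\end{prop}

The proof of Theorem~\ref{main} has two parts. In
Section~\ref{continuous} we construct a copy of $F$ that can be found to
any prescribed accuracy from a bounded window. In Sections \ref{moving}
and \ref{theproof} we resample its zeros without changing their law. Each
zero is eventually replaced by a proposal in a rejection sampler. The
proposal is known exactly, and approximate knowledge of the function is
enough to decide whether it is accepted. Rigidity prevents us from moving
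one zero at a time, so we move finite blocks of zeros and keep ten power
sums of each block fixed. Ten zeros of the block absorb these constraints
and are passed on to a larger block.

Several of the devices come from earlier work. Turning approximate samples
into exact ones by localization and rejection is an idea from the
simulation of diffusions \cite{BR,BZ}. To treat infinitely many blocks at
once we use a decomposition of Kalikow type \cite{Ka}, as is done for spin
systems in \cite{GGL}. Our hierarchy of blocks is a variant of the
clumpings of Holroyd--Peres \cite{HP}. In Lemma~\ref{pieces} we extend a
device of Spinka \cite[\S1.1]{Sp2}, who splits a rare event into coin
tosses held by the sites that it affects. The conditional laws of the
zeros are found by polynomial approximation, as in \cite{GP}.

\section{Background}

In this section we fix notation, recall some properties of $F$, and put
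the Poisson input into a convenient form. The letters $C,c$ denote
positive absolute constants. We write $\br z=1+|z|$, so that
$\br{z+w}\le\br z\br w$. Integrals over plane sets are with respect to
area.

For an entire function $f$, put $f^*(z)=|f(z)|e^{-|z|^2/2}$. If $g$ is an
isometry of $\C$ and $a=g(0)$, we let
$$U_gf(z)=e^{\bar az-|a|^2/2}f(g^{-1}z)\qquad\text{or}\qquad
U_gf(z)=e^{\bar az-|a|^2/2}\,\overline{f(g^{-1}z)},$$
according as $g$ preserves or reverses orientation. Then
$(U_gf)^*=f^*\circ g^{-1}$. We call the operators $\theta U_g$,
$|\theta|=1$, the \emph{lifts} of $g$. A product of lifts is a lift of the
product, and lifts preserve the law of $F$. Translating $z$ to the origin,
we get from the mean value inequality and the maximum principle that
\begin{equation}\label{max}
f^*(z)^2\le C\int_{D(z,1)}(f^*)^2,\qquad f^*(z)\le C\max_{\partial Q}f^*,
\end{equation}
where $Q$ is any square of diameter at most $1$ that contains $z$.

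\begin{lem}\label{gauss}
Let $f$ be a centered complex Gaussian entire function, and let $\phi>0$
be a function such that $\log\phi$ is $2$-Lipschitz and
$\E\int(f^*\phi)^2\le A$. Then $f^*\phi$ tends to zero at infinity almost
surely, and
$$\Prob\big(\sup f^*\phi>t\big)\le2e^{-ct^2/A}.$$
\end{lem}

\begin{proof}
By \eqref{max}, $(f^*\phi)^2(z)\le C\int_{D(z,1)}(f^*\phi)^2$. Let
$J=\int_\C(f^*\phi)^2$. Then $J/\E J$ is an average of exponential
variables of mean $1$, so $\E e^{J/(2\E J)}\le2$ by Jensen's inequality.
Both assertions follow.
\end{proof}

Let $\bcal$ be the separable Banach space of entire functions with
$f^*(z)=o(|z|^2)$, with the equivalent norms
$$\|f\|_x=\sup_z f^*(z)\br{z-x}^{-2},\qquad x\in\C .$$
Let $F^{[k]}$ be the partial sum of \eqref{GEF} of degree $k$. Since
$\E F^*(z)^2=1$, Lemma~\ref{gauss} shows that $F\in\bcal$ almost surely,
that $F^{[k]}\to F$ in $\bcal$ in probability, and that
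\begin{equation}\label{moments}
\E\|F\|_x^p\le(Cp)^{p/2},\qquad p\ge1,\ x\in\C .
\end{equation}
We denote the law of $F$ on $\bcal$ by $\ga$.

\begin{prop}\label{ac}{\rm \cite[\S\S2.4, 3.4]{HKPV}}
The zeros of $F$ are almost surely simple, and they have joint intensities
of all orders. Thus, if $A\subset\C^N$ has Lebesgue measure zero, then
almost surely no $N$-tuple of distinct zeros belongs to $A$.
\end{prop}

We shall verify \eqref{finitary} with sequences. Write $\om_k\to\om$ if,
on each bounded set, $\om_k$ coincides with $\om$ for all large $k$.

\begin{defin}
A measurable function $X$ of the Poisson configuration is \emph{finitary}
if there is a set $\Omega_0$ of full measure such that $X(\om_k)=X(\om)$
for large $k$ whenever $\om_k\to\om$ in $\Omega_0$. A function $X$ with
values in a metric space is \emph{continuous} if instead
$X(\om_k)\to X(\om)$.
\end{defin}

A similar distinction is discussed in \cite[\S2]{MS}. We call a point
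process, possibly marked, finitary if its restrictions to bounded sets are
finitary. This agrees with \eqref{finitary}. If $V$ is a finitary point
process, each $v\in V(\om)$ belongs to $V(\om_k)$ for large $k$, so the
definition also applies to quantities attached to the points of $V$. We
shall remove countably many null sets from $\Omega_0$ without comment.

\begin{theo}\label{SWtheo}{\rm \cite[Proposition~4]{SW}}
There is an equivariant finitary map that takes $\Pi$ to a pair of
independent Poisson processes of intensity $1$.
\end{theo}

Say that an infinite locally finite set is in \emph{general position} if
no three of its points are collinear and none is equidistant from two
others. Each point $v$ of such a set has a \emph{frame} $g_v$. This is the
isometry with $g_v(0)=v$ whose inverse takes the nearest neighbor of $v$
to the positive real axis and the second nearest neighbor to the upper
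half-plane. Suppose that $v$ carries a uniform random mark, which we split
into infinitely many independent uniform variables. To \emph{sample at
$v$} from a given law means to apply a fixed Borel sampling rule, in the
coordinate $g_v^{-1}z$, to a variable not used before. This operation is
equivariant.

We also use a standard property of Voronoi tessellations. For a nonempty
stationary point process, the cells are almost surely bounded convex
polygons, they form a locally finite family, and each is determined by the
points in a bounded window.

\begin{lem}\label{net}
There is an equivariant finitary marked point process $V$ in general
position such that distinct points of $V$ are more than $1$ apart, every
point of $\C$ is within distance $1$ of $V$, and, given $V$, the marks are
independent and uniform on $[0,1]$.
\end{lem}

\begin{proof}
Let $\Pi_1,\Pi_2$ be given by Theorem~\ref{SWtheo}. Keep those $x\in\Pi_1$
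whose Voronoi cell $T$ contains exactly one point $y$ of $\Pi_2$, and mark
$x$ with the proportion of the area of $T$ that lies in $D(x,|y-x|)$. The
kept set is nonempty by ergodicity, and given this set the marks are
independent and uniform. At each kept point, sample a sequence of
independent, uniformly marked Poisson processes of intensity $1$ in its
Voronoi cell with respect to the kept set. Taking unions over the cells,
we obtain a finitary sequence $\Pi^{(1)},\Pi^{(2)},\dots$ of independent
marked Poisson processes in $\C$.

In round $k$, accept each point of $\Pi^{(k)}$ that is at distance greater
than $1$ from the other points of $\Pi^{(k)}$ and from all points accepted
earlier. Let $V$ be the set of accepted points. The set of points at
distance greater than $1$ from $V$ is open. It is almost surely empty,
because every rational disk contains, for some $k$, a point of $\Pi^{(k)}$
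at distance greater than $1$ from the rest of $\Pi^{(k)}$. Hence, after
finitely many rounds, the closed unit disks about the accepted points
cover a given bounded set $B$, and no further point is accepted in $B$.
The outcome of these rounds near $B$ depends on a bounded window, so $V$
is finitary. The other properties are clear.
\end{proof}

Sample a uniform label at each $v\in V$, and let $\gcal$ be the
$\sigma$-algebra generated by $V$ and the labels. The remaining randomness
at each point is divided into independent batches numbered $0,1,2,\dots$.

Given $1<L_1<L_2<\cdots$ with $L_n\to\infty$, let $V_0=V$, and let $V_n$
be the set of $v\in V$ whose label is the smallest in $V\cap D(v,L_n)$.
Almost surely the $V_n$ are nonempty and decrease to the empty set, and
$V_n$ is $L_n$-separated. Define $\pi_n:V\to V_n$ by letting $\pi_0(v)=v$
and letting $\pi_n(v)$ be the point of $V_n$ nearest to $\pi_{n-1}(v)$. By
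induction on $n$, the fibers of $\pi_n$ are finite, and both the values
and the fibers are finitary.

\begin{lem}\label{merge}
The $L_n$ can be chosen so that, almost surely, any $u,v\in V$ satisfy
$\pi_n(u)=\pi_n(v)$ for all large $n$.
\end{lem}

\begin{proof}
Given $L_1,\dots,L_{n-1}$, choose $b\ge1$ so that
$\pi_{n-1}(V\cap D(0,n))\subset D(0,b)$ with probability at least
$1-2^{-n}$, and take $L_n\ge2^{n+2}b$. The Voronoi cell $T$ of a point $v$
of $V_n$ is convex and contains $D(v,L_n/2)$. So $D(x,b)\subset T$ for all
$x$ in $v+(1-2b/L_n)(T-v)$, a set which has at least the proportion
$1-2^{-n}$ of the area of $T$. By stationarity (the mass transport
principle), $D(0,b)$ lies in a single cell with probability at least
$1-2^{-n}$. Now apply the Borel--Cantelli lemma.
\end{proof}

We fix such a sequence. For $v\in V_{n-1}\setminus V_n$, put
$v^+=\pi_n(v)$. By Lemma~\ref{merge}, the edges $\{v,v^+\}$ form a
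spanning tree of $V$, and the path between any two vertices is finitary.

\section{A continuous coding}\label{continuous}

Our first goal is a version of Theorem~\ref{main} in which equality in
\eqref{finitary} is relaxed to approximation.

\begin{defin}
A function $f$ of the Poisson configuration with values in $\bcal$ is
\emph{admissible} if it is continuous, the field $f^*$ is equivariant, and
the conditional law of $f$ given $\gcal$ is $\ga$.
\end{defin}

\begin{prop}\label{start}
There is an admissible function $F_0$ that depends only on $\gcal$ and on
batch $0$.
\end{prop}

For a Borel set $T\subset\C$, let $\ga_T$ be the law of the centered
complex Gaussian entire function with covariance
$$K_T(z,w)=\frac1\pi\int_Te_\zeta(z)\overline{e_\zeta(w)}\,d^2\zeta,\qquad
e_\zeta(z)=e^{z\bar\zeta-|\zeta|^2/2}.$$
We have $K_\C(z,w)=e^{z\bar w}$, so $\ga_\C=\ga$. A lift of $g$ takes
$e_\zeta$ to a unimodular multiple of $e_{g\zeta}$, and hence takes
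$\ga_T$ to $\ga_{gT}$. Put $\nu(f)=\sup_zf^*(z)e^{|z|}$. Since
$e_\zeta^*(z)=e^{-|z-\zeta|^2/2}$, Lemma~\ref{gauss} gives
\begin{equation}\label{nutail}
\ga_T(\nu>t)\le2e^{-ct^2}\qquad\text{for }T\subset D(0,1).
\end{equation}

Let $T_v\subset D(v,1)$ be the open Voronoi cell of $v$ in $V$. We shall
obtain $F_0$ as a sum of independent functions with laws $\ga_{T_v}$. If
each were simply sampled at its own vertex, no bounded window could rule
out a huge summand far away. The next lemma removes this difficulty.

\begin{lem}\label{pieces}
Using batch $0$, one can attach finitary entire functions $f_v$ to the
points $v\in V$ so that:
\begin{enumerate}
\item[(i)] $f_{gv}(g\om)=f_v(\om)$ for every isometry $g$;
\item[(ii)] given $\gcal$, the $f_v$ are independent with laws
$\ga_{g_v^{-1}T_v}$;
\item[(iii)] there is a finitary $r_0<\infty$ such that
$\nu(f_v)\le C\br v^{3/2}$ whenever $|v|>r_0$.
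\end{enumerate}
\end{lem}

\begin{proof}
At each $x\in V$, sample independent bits $\beta_{x,i}$, $i\ge1$, with
$\Prob(\beta_{x,i}=1)=(i+1)^{-2}$. Let $i(x,v)$ be the rank of $v$ when
$V$ is listed in order of distance from $x$. Let $d_v$ be the distance
from $v$ to the nearest $x\in V$ with $\beta_{x,i(x,v)}=0$. Then $d_v$ is
finite and finitary. Different $v$ use disjoint sets of bits, so the $d_v$
are independent given $\gcal$. Since a disk of radius $r$ contains at most
$C\br r^2$ points of $V$,
\begin{equation}\label{q}
q_v(r):=\Prob(d_v>r\mid\gcal)=\prod_{x\in V,\ |x-v|\le r}(i(x,v)+1)^{-2}
\ge e^{-C\br r^3}.
\end{equation}

Sample $\eta_v$ uniformly from $[q_v(d_v),q_v(d_v-)]$, where $q_v(0-)=1$.
The $\eta_v$ are finitary, and given $\gcal$ they are independent and
uniform on $[0,1]$. With $T=g_v^{-1}T_v$, the quantile
$$\nu_v=\inf\{t\ge0:\ga_T(\nu>t)\le\eta_v\}$$
has the law of $\nu$ under $\ga_T$. Sample $f_v$ from the regular
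conditional law of $\ga_T$ given $\nu=\nu_v$. Then (i) and (ii) hold, and
by \eqref{nutail} and \eqref{q},
$$\nu(f_v)=\nu_v\le C\sqrt{\log(2/\eta_v)}\le C\br{d_v}^{3/2}.$$

Let $o$ be the point of $V$ nearest to $0$. The whole sequence
$(\beta_{o,i})$ is finitary, and it has only finitely many nonzero terms.
So there is a finitary $r_0$ such that $\beta_{o,i(o,v)}=0$ for
$|v|>r_0$. For these $v$ we have $d_v\le|v-o|\le\br v$, which proves
(iii).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{start}]
The map $g\mapsto U_g$ is multiplicative only up to a phase, so we choose
the lifts of the frames along the spanning tree. There is a unique family
of lifts $\widetilde U_v$ of the frames $g_v$ such that
\begin{equation}\label{gauge}
\widetilde U_v=\widetilde U_{v^+}\,U_{g_{v^+}^{-1}g_v}\qquad(v\in V)
\end{equation}
and $\widetilde U_o=U_{g_o}$. Each $\widetilde U_v$ is determined by the
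frames on the path from $v$ to $o$, and is therefore finitary. Put
$$F_0=\sum_{v\in V}\widetilde U_vf_v .$$
For $|v|>r\ge1$ we have $\br v^{3/2}\le r^{-1/2}\br z^2\br{z-v}^2$. Hence,
for $r\ge\max(r_0,1)$,
$$\br z^{-2}\sum_{|v|>r}(\widetilde U_vf_v)^*(z)
\le Cr^{-1/2}\sum_{v\in V}\br{z-v}^2e^{-|z-v|}\le Cr^{-1/2}.$$
So the series converges in $\bcal$. Its partial sums and $r_0$ are
finitary, so $F_0$ is continuous. Given $\gcal$, the summands are
independent with laws $\ga_{T_v}$, and thus $F_0$ has law $\ga$.

If $\om$ is replaced by $g\om$, the frames become $gg_v$, and their lifts
$U_g\widetilde U_v$ satisfy \eqref{gauge}. Two solutions of \eqref{gauge}
differ by a common unimodular factor. Therefore
$F_0(g\om)=\theta U_gF_0(\om)$ with $|\theta|=1$, and $F_0^*$ is
equivariant.
\end{proof}

\section{Resampling a block of zeros}\label{moving}

Throughout this section we condition on $\gcal$, so that the sets $V_n$,
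the maps $\pi_n$, the cells $T_v$ and the frames are fixed.

We first enclose the zeros in squares. The \emph{dyadic squares} of the
cell $T_v$ are the images under $g_v$ of the standard open dyadic squares
of side at most $1$. For a square $W$, let $\lambda W$ be the concentric
square enlarged $\lambda$ times. Given a zero $a\in T_v$ of $f\in\bcal$,
let $Q_a$ be the largest dyadic square that contains $a$ and no other
point of $Z_f\cap T_v$. Let $W_a$ be the largest dyadic square such that
$$a\in W_a,\qquad 3W_a\subset Q_a\cap T_v .$$
We call $f$ \emph{regular} if each of its zeros is simple, lies in a cell
and has such squares, and we then put $\wcal(f)=\{W_a:a\in Z_f\}$. By
Proposition~\ref{ac}, $\ga$-almost every $f$ is regular.

The sets $Q_a\cap T_v$ are disjoint. So the squares $3W_a$ are disjoint
and form a locally finite family, and $2W_a$ has diameter less than $1$.
If $a,b\in T_v$ are zeros, a dyadic square containing $W_a$ either
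contains $W_b$ or is disjoint from it. It follows that
\begin{equation}\label{stable}
\text{the squares in $T_v$ do not change if each zero $a\in T_v$ is moved
within $W_a$.}
\end{equation}

Next we group the squares into blocks. Let $\acal_0=\wcal(f)$. For $n\ge1$
and $v\in V_n$, the \emph{block of $v$ at stage $n$} consists of the
squares of $\acal_{n-1}$ that lie in cells $T_u$ with $\pi_n(u)=v$. List
them as $W_1,\dots,W_N$, in the lexicographic order of their centers in
the frame of $v$. We call $v$ \emph{active} if $N>10$. The family
$\acal_n$ consists of the last ten squares of each active block, together
with all squares of the other blocks.

For the rest of this section we fix the stage $n$. Let $v$ be active. For
$\zeta\in W_1\times\dots\times W_N$, put $w_i=g_v^{-1}\zeta_i$ and
$$\Psi(\zeta)=(y,s),\qquad y=(w_1,\dots,w_{N-10}),\qquad
s=\Big(\sum_{i=1}^Nw_i^j\Big)_{j=1}^{10}.$$
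Ten points are determined up to order by their first ten power sums, and
the $W_i$ are disjoint. So $\Psi$ is injective. Its real Jacobian has
absolute value $(10!)^2|\Delta(\zeta_{N-9},\dots,\zeta_N)|^2\ne0$, where
$\Delta$ is the Vandermonde determinant. Thus $\Psi$ is a diffeomorphism
onto a bounded open subset of $\C^N$.

Write $P_\zeta(z)=\prod_i(z-\zeta_i)$, and let $x_i$ and $\ell_i$ be the
center and the side of $W_i$. We call an open dyadic cube
$Y\times S\subset\C^{N-10}\times\C^{10}$ \emph{small} if its closure lies
in the image of $\Psi$, and if any
$\zeta,\zeta'\in\Psi^{-1}(\overline{Y\times S})$ with the same $s$ satisfy
\begin{gather}
\left|\frac{P_{\zeta'}(z)}{P_\zeta(z)}-1\right|\le\tfrac12\br{z-v}^{-11}
\quad\text{for }z\notin\textstyle\bigcup_i2W_i,\label{small1}\\
\sum_{i=1}^N\br{x_i-v}^4\,\frac{|\zeta_i'-\zeta_i|}{\ell_i}\le1 .
\label{small2}
\end{gather}
By Newton's identities, $P_{\zeta'}-P_\zeta$ has degree at most $N-11$
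when $\zeta$ and $\zeta'$ have the same $s$. Its coefficients tend to zero
with $\zeta'-\zeta$. Also $|P_\zeta(z)|\br z^{-N}$ is bounded below off
$\bigcup2W_i$, uniformly in $\zeta$. Hence each point of the image of
$\Psi$ has a neighborhood in which all dyadic cubes are small. The maximal
small cubes are therefore disjoint and cover the image up to a null set.

We call a regular $f$ \emph{good} if, for every active $v$, the zeros
$\zeta$ of $f$ in the block of $v$ satisfy $\Psi(\zeta)\in Y_v\times S_v$
for a maximal small cube $Y_v\times S_v$. There are only countably many
possible blocks, so $\ga$-almost every $f$ is good by
Proposition~\ref{ac}.

Let $f$ be good, let $v$ be active, and let $s$ be the vector of power
sums of its block. For $y\in\overline{Y_v}$ we define the \emph{move}
\begin{equation}\label{move}
M_v^yf=f\,\frac{P_{\zeta(y)}}{P_\zeta},\qquad \zeta(y)=\Psi^{-1}(y,s).
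\end{equation}
If $y\in Y_v$, then by \eqref{stable} $M_v^yf$ is good and has the same
squares, blocks and cubes as $f$. Moves at different blocks commute.

For $\Gamma\subset V_n$, put
$\sigma_\Gamma(z)=\sum_{u\in\Gamma}\br{z-u}^{-11}$. Since $V$ is
separated, $\sigma_\Gamma\le C$. Since $|u-x|\le\br{z-u}\br{z-x}$, we also
have
\begin{equation}\label{sigma}
\sigma_\Gamma(z)\le Cr^{-4}\br{z-x}^4
\qquad\text{if $|u-x|>r$ for all $u\in\Gamma$.}
\end{equation}

\begin{lem}\label{product}
Let $f$ be good and let $\Gamma$ be a finite or infinite set of active
vertices. Choose a move at each $u\in\Gamma$, and let $H$ be the product
of the corresponding rational factors in \eqref{move}. Outside the doubled
squares of these blocks,
\begin{equation}\label{H}
|H-1|+\big|\log|H|\big|\le C\sigma_\Gamma .
\end{equation}
The function $fH$ is entire, its zeros are those of $f$ after the moves,
and
\begin{equation}\label{fH}
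(fH-f)^*(z)\le C\sigma_\Gamma(z)\sup_{D(z,1)}f^*\qquad(z\in\C).
\end{equation}
In particular $fH\in\bcal$, and $\|fH\|_x\le C\|f\|_x$ for all $x$.
\end{lem}

\begin{proof}
A compact set meets only finitely many doubled squares. So \eqref{small1}
and the bound $\sigma_\Gamma\le C$ give the convergence of the product,
the description of the zeros, and \eqref{H}. This proves \eqref{fH}
outside the doubled squares. If $z$ lies in one of them, say $2W$, then
\eqref{H} holds on $\partial(2W)$, and we apply the second inequality of
\eqref{max} to $fH-f$. It remains to note that $\sigma_\Gamma$ changes by
a bounded factor over distances at most $1$.
\end{proof}

With the notation of \eqref{move}, put $h=f/P_\zeta$. Let
$\rho_v(\,\cdot\mid f)$ be the probability density on $\overline{Y_v}$
proportional to
\begin{multline}\label{density}
\frac{|\Delta(\zeta_1(y),\dots,\zeta_N(y))|^2}
{|\Delta(\zeta_{N-9}(y),\dots,\zeta_N(y))|^2}\;
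\prod_{i=1}^N|h(\zeta_i(y))|^2\\
\times\exp\left\{-\frac1\pi\int_\C
\Big[\big((M_v^yf)^*\big)^2-(f^*)^2\Big]\right\}.
\end{multline}
By \eqref{fH}, the integrand is bounded in absolute value by
$C\|f\|_v^2\br{z-v}^{-7}$. The density depends only on $f^*$, and it is
unchanged if an isometry is applied to all the data. Indeed
$h^*=f^*/|P_\zeta|$, and $\sum|\zeta_i(y)|^2-\sum|\zeta_i(y)-v|^2$ does
not depend on $y$, because $\sum\zeta_i(y)$ is fixed.

Let $\kcal_v$ be the Markov kernel that replaces a good $f$ by $M_v^yf$,
where $y$ has density $\rho_v(\,\cdot\mid f)$. If $v$ is not active for
$f$, then $\kcal_v$ leaves $f$ unchanged.

\begin{lem}\label{gibbs}
For each $v\in V_n$, the kernel $\kcal_v$ preserves $\ga$. If the block
and the cube at $v$ are fixed, then $M_v^yf\in\bcal$ and $\rho_v(y\mid f)$
are jointly continuous in $f$ and $y$.
\end{lem}

\begin{proof}
Fix one of the countably many possible values
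$\tau=(W_1,\dots,W_N;Y\times S)$ of the block and the cube at $v$. Let
$E$ be the set of $f\in\bcal$ that have exactly one zero $\zeta_i$,
counting multiplicity, in each $\overline{W_i}$, with
$\zeta\in\Psi^{-1}(Y\times S)$. By Hurwitz's theorem and
Proposition~\ref{ac}, $E$ is open and $\ga(\partial E)=0$. Formulas
\eqref{move} and \eqref{density} define a Markov kernel $\kcal$ on all of
$E$, and the proof of \eqref{fH} gives
$$(M_v^yf-f)^*(z)\le C\|f\|_v\br{z-v}^{-9}\qquad(f\in E,\ y\in\overline Y).$$
The functions $h$ and $M_v^yf$ depend continuously on $(f,y)$ for locally
uniform convergence. Together with this bound and dominated convergence,
that proves the continuity assertions on $E\times\overline Y$.

On the polynomials of degree at most $k$, the law of $F^{[k]}$ has density
proportional to $\exp(-\frac1\pi\int(f^*)^2)$. For $k\ge N$, parametrize
the polynomials in $E$ by $f=hP_\zeta$, where $h$ has degree at most $k-N$
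and has no zeros in $\bigcup\overline{W_i}$. Up to sign, the complex
Jacobian of $\zeta\mapsto P_\zeta$ is $\Delta(\zeta)$, and that of
$(h,P_\zeta)\mapsto hP_\zeta$ is the resultant $\prod h(\zeta_i)$. We now
change variables from $\zeta$ to $(y,s)$. We find that, given
$F^{[k]}\in E$ and given $h$ and $s$, the variable $y$ has density
proportional to \eqref{density}. Hence
$$\E\,(1_E\kcal\phi)(F^{[k]})=\E\,(1_E\phi)(F^{[k]})$$
for every bounded continuous $\phi$ on $\bcal$. Both $1_E\kcal\phi$ and
$1_E\phi$ are bounded and are continuous off $\partial E$. Letting
$k\to\infty$, we conclude that $\kcal$ preserves $\ga|_E$.

Let $E_\tau\subset E$ be the set of good $f$ whose data at $v$ are $\tau$.
For $f\in E$ and $y\in Y$, each of $f$ and $M_v^yf$ is obtained from the
other by a move. So $f\in E_\tau$ if and only if $M_v^yf\in E_\tau$.
Therefore $\kcal$ preserves $\ga|_{E_\tau}$, and on $E_\tau$ it agrees
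with $\kcal_v$. Summing over $\tau$ completes the proof.
\end{proof}

The last lemma of this section bounds the influence of distant blocks.

\begin{lem}\label{influence}
There is an absolute constant $C_0$ with the following property. Let $f$
be good, let $v$ be active, and let $f_1,f_2$ be obtained from $f$ by
moving finitely many blocks $u\ne v$ to points of $Y_u$. If $f_1$ and
$f_2$ have the same zeros in all blocks $u$ with $|u-v|\le r$, then
$$\left|\log\frac{\rho_v(y\mid f_2)}{\rho_v(y\mid f_1)}\right|
\le C_0\big(1+\|f\|_v^2\big)r^{-4},\qquad y\in\overline{Y_v}.$$
\end{lem}

\begin{proof}
We have $f_2=f_1H$, where $H$ is as in Lemma~\ref{product} for a set
$\Gamma$ of vertices at distance greater than $r$ from $v$. Also
$\|f_i\|_v\le C\|f\|_v$. The factor $G=P_{\zeta(y)}/P_\zeta$ of the move
at $v$ is the same for $f_1$ and $f_2$. The difference of the two
integrands in \eqref{density} is
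$$\big[(f_2^*)^2-(f_1^*)^2\big]\big(|G|^2-1\big)
=\big[((f_1G)^*)^2-(f_1^*)^2\big]\big(|H|^2-1\big).$$
Outside the doubled squares of the block of $v$, we estimate the left side
by \eqref{fH} and \eqref{small1}. Inside them, we estimate the right side
by \eqref{fH} and \eqref{H}. In both cases the absolute value is at most
$$C\|f\|_v^2\br{z-v}^{-7}\sigma_\Gamma(z)\le C\|f\|_v^2\,r^{-4}\br{z-v}^{-3},$$
by \eqref{sigma}. So the two exponents differ by at most
$C\|f\|_v^2r^{-4}$.

The ratio of the two products in \eqref{density} is
$\prod_i|H(\zeta_i(y))|^2$. On $2W_i$ the function $\log|H|$ is harmonic
and is bounded by $Cr^{-4}\br{x_i-v}^4$. Its gradient on $W_i$ is
therefore at most $Cr^{-4}\br{x_i-v}^4/\ell_i$. By \eqref{small2}, the
oscillation of $\sum_i\log|H(\zeta_i(y))|$ over $\overline{Y_v}$ is at
most $Cr^{-4}$.

Thus the logarithm of the ratio of the two densities has oscillation at
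most $C(1+\|f\|_v^2)r^{-4}$. It vanishes somewhere, since both densities
have integral $1$. The lemma follows.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{theproof}

We now resample all the blocks of one stage.

\begin{prop}\label{stage}
Let $n\ge1$, and let $f$ be an admissible function that depends only on
$\gcal$ and batches $0,\dots,n-1$. Using batch $n$, one can choose
finitary points $y_v\in Y_v$, for the active $v\in V_n$, so that the
function $\hat f$ obtained from $f$ by all the moves $M_v^{y_v}$ is
admissible.
\end{prop}

The function $f$ is almost surely good. Its squares in each cell are
finitary, by the continuity of $f$, Hurwitz's theorem and \eqref{stable}.
Hence the blocks are finitary. So are the cubes, because $\Psi(\zeta)$ is
continuous and the maximal small cubes are open and disjoint.

Put $\alpha_{-1}=0$ and $\alpha_j=\exp(-\sum_{i\ge j}16^{-i})$ for
$j\ge0$. At each $v\in V_n$, sample independent variables $t_v$,
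$\theta_v$ and $j_v$. The first two are uniform on $[0,1]$, and
$$\Prob(j_v=j)=\alpha_j-\alpha_{j-1},\qquad j\ge0 .$$
Let
$$m_v=\Big\lceil\big(C_0(1+\|f\|_v^2)\big)^{1/4}+\theta_v\Big\rceil .$$
The number being rounded is continuous and is almost surely not an
integer, so $m_v$ is finitary. For $u,v\in V_n$, draw an arrow from $v$ to
$u$ if
$$t_u<t_v\qquad\text{and}\qquad|u-v|\le2^{j_v}m_v .$$
The resulting directed graph has no directed cycles.

\begin{lem}\label{clan}
Almost surely, only finitely many vertices can be reached from any given
vertex by following arrows.
\end{lem}

\begin{proof}
We condition on $\gcal$. Since $\Prob(j_v\ge j)\le C16^{-j}$, the
probability that $2^{j_v}m_v\ge d$, given $m_v$, is at most $C(m_v/d)^3$.
Since $m_v\le C(1+\|f\|_v)^{1/2}$, it follows from \eqref{moments} that
$\E m_v^{3k}\le(Ck)^{3k/4}$. The times of $k+1$ distinct vertices are in
decreasing order with probability $1/(k+1)!$. So by H\"older's inequality,
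the expected number of directed paths $v_0,v_1,\dots,v_k$ from a fixed
$v_0$ is at most
$$\frac{(Ck)^{3k/4}}{(k+1)!}\sum_{v_1,\dots,v_k}\ \prod_{i=1}^k
\frac{C}{|v_i-v_{i-1}|^{3}}\le\frac{C^kk^{3k/4}}{k!},$$
where the sum is over sequences with $v_0,\dots,v_k$ distinct. This tends
to zero. Thus the directed paths from $v_0$ have bounded length almost
surely. Each vertex has finitely many outgoing arrows, so the lemma
follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{stage}]
By Lemma~\ref{clan}, we may define $y_v$ by recursion along the arrows.
For $j\le j_v$, let $f_{v,j}$ be obtained from $f$ by applying
$M_u^{y_u}$ for all active $u$ with $t_u<t_v$ and $|u-v|\le2^jm_v$. Put
$\rho_{v,j}=\rho_v(\,\cdot\mid f_{v,j})$ and $\rho_{v,-1}=0$. By
Lemma~\ref{influence} and the choice of $m_v$, we have
$\rho_{v,j}\ge\exp(-16^{-(j-1)})\rho_{v,j-1}$ for $j\ge1$. Therefore
\begin{equation}\label{kalikow}
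p_{v,j}=\frac{\alpha_j\rho_{v,j}-\alpha_{j-1}\rho_{v,j-1}}
{\alpha_j-\alpha_{j-1}}
\end{equation}
is a continuous probability density on $\overline{Y_v}$. Write
$p_v=p_{v,j_v}$. Sample at $v$ independent pairs $(y_{v,i},b_{v,i})$,
$i\ge1$, uniform on $Y_v\times[0,1]$. Let $y_v$ be the first proposal
$y_{v,i}$ that satisfies
\begin{equation}\label{accept}
b_{v,i}\max p_v<p_v(y_{v,i}).
\end{equation}
The variables used for these pairs play no part in the definition of
$p_v$. So $y_v$ has conditional density $p_v$, and almost surely equality
never holds in \eqref{accept}. The construction is equivariant, and hence
so is $\hat f^*$.

Let $f_{(r)}$ be obtained from $f$ by the moves $M_v^{y_v}$ with
$|v|\le r$. Suppose that $f'$ is obtained from $f_{(r)}$ by any moves at
vertices with $|v|>r$. Applying Lemma~\ref{product} twice and using
\eqref{sigma}, we get
\begin{equation}\label{tail}
\|f'-f_{(r)}\|_0\le\ep_r(f):=
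C\sup_z\,f^*(z)\br z^{-2}\min\{1,r^{-4}\br z^4\}.
\end{equation}
Here $\ep_r$ is a continuous seminorm on $\bcal$, and $\ep_r(f)\to0$ as
$r\to\infty$ because $f^*(z)=o(|z|^2)$.

\smallskip\noindent{\it The law of $\hat f$.}
Repeat the construction with the same random variables, but move only the
blocks of the finite set $V_n\cap D(0,k)$. Call the result $\hat f_k$. Now
$f_{v,j}$ and $p_{v,j}$ are defined for every $j$. Condition on $\gcal$
and on the times, and visit the vertices in order of increasing time.
Suppose that $v$ is active, and let $\tilde f$ be the function obtained
just before the visit to $v$. Then $f_{v,j}=\tilde f$ for large $j$.
Condition also on $f$, on all the $m_u$, and on the indices and proposals
of the earlier visits. The variable $j_v$ is independent of these. So by
\eqref{kalikow} the conditional density of $y_v$ is
$$\sum_{j\ge0}(\alpha_j-\alpha_{j-1})p_{v,j}
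=\lim_{j\to\infty}\alpha_j\rho_{v,j}=\rho_v(\,\cdot\mid\tilde f).$$
Each visit thus applies the kernel $\kcal_v$. By Lemma~\ref{gibbs},
$\hat f_k$ has law $\ga$ given $\gcal$.

By Lemma~\ref{clan}, for fixed $r$ and large $k$ the finite construction
gives the original values of $y_v$ for $|v|\le r$. Then
$\|\hat f_k-\hat f\|_0\le2\ep_r(f)$ by \eqref{tail}. Hence
$\hat f_k\to\hat f$ almost surely, and $\hat f$ has law $\ga$ given
$\gcal$.

\smallskip\noindent{\it The $y_v$ are finitary.}
Let $\om_k\to\om$ in $\Omega_0$, and fix an active vertex $v$ of $\om$.
Consider $v$ and the finitely many vertices reached from it. For large
$k$, their outgoing arrows, frames, blocks, cubes, integers $m_u,j_u$ and
sequences $(y_{u,i},b_{u,i})$ are the same for $\om_k$ as for $\om$.

Let $u$ be an active vertex among these. Assume inductively that
$y_{u'}(\om_k)=y_{u'}(\om)$ for large $k$ whenever $u'$ is active and
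there is an arrow from $u$ to $u'$. Since $f(\om_k)\to f(\om)$,
Lemma~\ref{gibbs} shows that $f_{u,j}(\om_k)\to f_{u,j}(\om)$ for
$j\le j_u$, and then that $p_u(\om_k)\to p_u(\om)$ uniformly on
$\overline{Y_u}$. For $\om$, the accepted proposal is determined by
finitely many strict inequalities between the two sides of \eqref{accept}.
These persist for large $k$, so $y_u(\om_k)=y_u(\om)$. By induction this
holds for $u=v$.

\smallskip\noindent{\it Continuity of $\hat f$.}
It follows from the last step and Lemma~\ref{gibbs} that $f_{(r)}$ is
continuous. By \eqref{tail},
$$\limsup_{k\to\infty}\|\hat f(\om_k)-\hat f(\om)\|_0\le2\ep_r(f(\om)),$$
and we let $r\to\infty$.
\end{proof}

\begin{proof}[Completion of the proof of Theorem~\ref{main}]
Starting with $F_0$ from Proposition~\ref{start}, apply
Proposition~\ref{stage} at stages $1,2,\dots$ to obtain admissible
functions $F_1,F_2,\dots$. By \eqref{stable}, they all have the same
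squares, and hence the same families
$\acal_0\supset\acal_1\supset\cdots$. These families are equivariant and
finitary.

Each point of $V_n$ contributes at most ten squares to $\acal_n$. By the
mass transport principle, the centers of the squares of $\acal_n$ form a
stationary point process of intensity at most $CL_n^{-2}$. Hence
$\bigcap\acal_n=\emptyset$ almost surely. Each square $W\in\acal_0$
therefore belongs to $\acal_{n-1}\setminus\acal_n$ for exactly one
$n=n(W)$, and $n(W)$ is finitary. At that stage, $W$ is one of the first
$N-10$ squares of the block of an active vertex $v$. The zero $a_W$ of
$F_{n(W)}$ in $W$ is thus the image under $g_v$ of a coordinate of $y_v$.
So $a_W$ is finitary. Since $W$ belongs to no later block, this zero is
never moved again.

Define
$$\Phi(\Pi)=\{a_W:W\in\acal_0\},$$
and let $\Phi$ be empty where the construction fails. The map $\Phi$ is
equivariant. A bounded Borel set $B$ meets a finite and finitary
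collection of squares. Hence $\Phi(\Pi)\cap B$ is finitary, and almost
surely it equals $Z_{F_n}\cap B$ for all large $n$. Every $Z_{F_n}$ has
the law of $Z_F$, and therefore so does $\Phi(\Pi)$.
\end{proof}

\section{Remarks}

The finitary property can also be expressed by a stopping radius. Let
$R(x)$ be the least integer $r\ge1$ such that the conditional law of
$\Phi(\Pi)\cap D(x,1)$, given $\Pi\cap D(x,r)$, is concentrated on one
configuration, which we call $Z_x$. We use the version of the conditional
law obtained by resampling $\Pi$ outside the disk. By \eqref{finitary} and
Fubini's theorem, for each $x$ we have almost surely
$$R(x)<\infty,\qquad Z_x=\Phi(\Pi)\cap D(x,1).$$
The event $\{R(x)\le r\}$, and the value of $Z_x$ on it, depend only on
$\Pi\cap D(x,r)$.

\begin{proof}[Proof of Corollary~\ref{dependent}]
Let $Z^{(r)}$ be the set of points $a$ for which
$$\{x:R(x)\le r,\ a\in Z_x\}$$
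has positive area. By Fubini's theorem, almost surely these sets are
contained in $\Phi(\Pi)$ and increase to it. They are equivariant, and
$Z^{(r)}\cap A$ depends only on the points of $\Pi$ within distance $r+1$
of $A$.
\end{proof}

Stopping radii are defined in the same way for random fields and for
random closed subsets of $\C^m$, with balls in place of disks. In the two
cases of Proposition~\ref{negative}, analytic continuation prevents them
from being finite.

\begin{proof}[Proof of Proposition~\ref{negative}]
Suppose that $X=X(\Pi)$ is such a coding. Choose $r$ so that, with
positive probability, $R(0)\le r$ and, in case (ii), $X$ meets the unit
ball. Let $\Pi'$ be an independent copy of $\Pi$. Let $\Pi''$ equal $\Pi$
in $D(0,r)$ and $\Pi'$ elsewhere. We use primes for the objects built from
these processes. Almost surely, for every rational point $q$ with $|q|>2r$
and $R'(q)\le r$, we have $X''=X'$ on $D(q,1)$.

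Condition on a typical value of $\Pi\cap D(0,r)$ in the event just chosen.
Then $X''$ is nonrandom on the unit ball. In case (i), $(X'')^2$ is real
analytic, so $X''$ is nonrandom everywhere. In case (ii), continuation
from a smooth point shows that $X''$ contains a nonrandom irreducible
hypersurface of $\C^m$, which is unbounded since $m\ge2$. Choose $x$ with
$|x|>2r+1$, on this hypersurface in case (ii), and choose a rational
$q\in D(x,1)$. The event $R'(q)\le r$ has positive probability. So the law
of $X'(x)$ has an atom in case (i), and $\Prob(x\in X')>0$ in case (ii).
Both are impossible, because the value of the Gaussian entire function at
$x$ is a nondegenerate Gaussian variable.
\end{proof}

The proof of Theorem~\ref{main} gives no estimate for the tail of $R(0)$.
We have also not shown that the coding can be made invertible. In view of
\cite{SW}, it is natural to ask whether $Z_F$ is finitarily isomorphic to
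the Poisson process.

\end{document}
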